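\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb}

\title{Soliton resolution on asymptotically de Sitter spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\pd}{\partial}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dvg}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\begin{abstract}
We determine the long-time behavior of large smooth solutions of semilinear Klein--Gordon equations on asymptotically de Sitter spaces, without symmetry assumptions. For an analytic potential, every bounded solution converges near each point of future infinity to a single static solution on de Sitter space. The limit is constant outside a rectifiable set of codimension one. For large mass, a bounded solution whose energy grows at most linearly is the sum of finitely many solitons, a radiation term, and an error tending to zero in energy. Every finite configuration of solitons occurs. For the focusing cubic equation in three space dimensions we show that all global solutions are bounded, so these results apply to every solution that does not blow up.
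\end{abstract}

\maketitle

\section{Introduction}

In this paper we prove soliton resolution for semilinear Klein--Gordon equations on asymptotically de Sitter spaces. The data may be arbitrarily large, neither they nor the metric need have any symmetry, and the decomposition holds for all large times with fixed solitons.

Two phenomena govern the problem. The first is that energy leaves each observer through a cosmological horizon, and that the flux through this horizon controls the whole time derivative of a large solution. The second is that solitons on an expanding background radiate forever. Each one makes the energy grow linearly in time, and this lets us count them.

The soliton resolution conjecture predicts that a global solution of a dispersive equation splits into solitons and radiation. For the energy-critical wave equation it was proved in the radial case by Duyckaerts, Kenig, and Merle \cite{DKM} in dimension three and by Jendrej and Lawrie \cite{JL} in all higher dimensions. Without symmetry it is known along a sequence of times \cite{DJKM}, while Chen, Holmer, and Shen \cite{CHS} have announced a counterexample to the version with fixed solitons. For the focusing cubic Klein--Gordon equation on Minkowski space, Nakanishi and Schlag \cite{NS} classified the dynamics up to energies slightly above that of the ground state. If a damping term is added, resolution is known for radial data \cite{BRS} and in one dimension \cite{CMY}.

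On asymptotically de Sitter spaces, Vasy \cite{V1} found the asymptotics of linear waves. Baskin \cite{B1,B2} proved Strichartz estimates and used them to construct small global solutions of semilinear equations. Small solutions have also been studied by Yagdjian \cite{Y1}, Nakamura \cite{Na}, Ebert and Reissig \cite{ER}, and Hintz and Vasy \cite{HV}, who obtain asymptotic expansions. Work on large solutions for non-convex potentials includes the sign-change theorems of Yagdjian \cite{Y2}, the simulations in \cite{BBY}, and the static defects computed by Basu and Vilenkin \cite{BV}. We know of no published resolution theorem in this setting, even on de Sitter space itself.

We work on $[t_0,\infty)\times Y$, where $Y$ is a closed connected manifold of dimension $n\geq1$, with the metric
\begin{equation}\label{eq:metric}
g=-dt^2+e^{2t}h(e^{-t},y,dy).
\end{equation}
Here $h$ is a family of Riemannian metrics on $Y$, smooth in $x=e^{-t}$ down to $x=0$. The spaces in \cite{V1,B2} have this form near future infinity. Given a smooth potential $W:\R^m\to\R$ with gradient $W'$, we consider the equation
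\begin{equation}\label{eq:main}
\Box_gu+W'(u)=0.
\end{equation}
All solutions in this paper are smooth. A solution is \emph{global} if it is defined on $[t_0,\infty)\times Y$, and \emph{bounded} if it is global and $\sup|u|<\infty$. The main example is the focusing cubic equation:
\begin{equation}\label{eq:cubic}
\Box_gu+\lambda u=u^3,\qquad n=3.
\end{equation}

On de Sitter space, with metric $-dt^2+e^{2t}dy^2$, the function $Q(e^ty)$ solves \eqref{eq:main} exactly when $Q$ satisfies the following equation on $\R^n$:
\begin{equation}\label{eq:static}
-\dvg(\nabla Q-z\,ZQ)+W'(Q)=0,\qquad Z=z\cdot\pd_z.
\end{equation}
We call a smooth solution of \eqref{eq:static} \emph{static}. A \emph{soliton} is a nonzero static solution for which $Q$, $ZQ$, and all their derivatives tend to zero at infinity. Equation \eqref{eq:cubic} has solitons for every $\lambda>5$ (Proposition~\ref{prop:example}).

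Given solitons $Q_1,\dots,Q_J$ and distinct points $y_1,\dots,y_J\in Y$, we set
\[
S_j(t,y)=\chi_j(y)\,Q_j\big(e^t\exp_{y_j}^{-1}y\big),\qquad
d_*(y)=\min\{1,d(y,y_1),\dots,d(y,y_J)\}.
\]
Here $\exp$ and $d$ refer to the metric $h|_{x=0}$, and the $\chi_j$ are cutoffs with small disjoint supports, equal to $1$ near $y_j$. We also fix a smooth function $\vartheta$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. As in \cite{B2}, the energy norm is defined using the metric $k_t=e^{2t}h$ induced on a time slice:
\[
\|(\phi,\psi)\|_{H_E(t)}^2=\frac12\int_Y\big(|\nabla\phi|_{k_t}^2+|\psi|^2+\lambda|\phi|^2\big)\,dk_t .
\]
We write $\cN(t)=\|(u,\pd_tu)(t)\|^2_{H_E(t)}$. Our main result is the following.

\begin{thm}\label{thm:resolution}
Suppose that $W$ is real-analytic, $W'(0)=0$, and $W''(0)=\lambda\operatorname{Id}$ with $\lambda>0$. Let $u$ be a bounded solution of \eqref{eq:main}.
\begin{enumerate}
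\item[(i)] Suppose that $\lambda=\frac{n^2}4+\nu^2$ with $\nu>0$. Then $\ell=\lim_{t\to\infty}\cN(t)/t$ exists in $[0,\infty]$. If $\ell<\infty$, there are $J\geq0$ distinct points $y_j$, solitons $Q_j$, and a smooth function $b:Y\setminus\{y_1,\dots,y_J\}\to\mathbb{C}^m$ so that
\begin{equation}\label{eq:resolution}
u=\sum_{j=1}^JS_j+\vartheta(e^td_*)\Re\big(e^{(i\nu-n/2)t}b\big)+\varepsilon,
\end{equation}
where $\|(\varepsilon,\pd_t\varepsilon)\|_{H_E(t)}\to0$ as $t\to\infty$ and $b=o(d_*^{-n/2})$ as $d_*\to0$. Moreover $\sup_Y|u-\sum S_j|\to0$, and $\ell=\sum\ell(Q_j)$, where
\[
\ell(Q_j)=\lim_{R\to\infty}\frac1{2\log R}\int_{|z|\leq R}\big(|\nabla Q_j|^2+|ZQ_j|^2+\lambda|Q_j|^2\big)\,dz>0.
\]
\item[(ii)] For any $\lambda>0$, if $\liminf_{t\to\infty}\|u(t)\|_{L^q(dk_t)}<\infty$ for some $1\leq q<\infty$, then there are finitely many points and solitons with $\sup_Y|u-\sum S_j|\to0$.
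\end{enumerate}
Conversely, given any finitely many distinct points and solitons, there is a bounded solution, defined for all large $t$, with $\sup_Y|u-\sum S_j|\to0$. It satisfies \eqref{eq:resolution} if $\lambda>\frac{n^2}4$.
\end{thm}

The expression $\Re(e^{(i\nu-n/2)t}b)$ is the asymptotic form of a linear wave \cite{V1}, so the case $J=0$ is scattering. In particular, a bounded solution with $\cN(t)=o(t)$ scatters, however large it is.

Some growth condition is needed for a finite decomposition, as the solution $u=\sqrt\lambda$ of \eqref{eq:cubic} shows. The next theorem, on which Theorem~\ref{thm:resolution} rests, requires no such condition and no assumption on the mass.

\begin{thm}\label{thm:profile}
Suppose that $W$ is real-analytic and that $u$ is a bounded solution of \eqref{eq:main}. For every $y\in Y$ there is a static solution $Q_y$ so that
\[
u\big(t,\exp_y(e^{-t}z)\big)\to Q_y(z)\qquad\text{as }t\to\infty,
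\]
with all derivatives in $(t,z)$, locally uniformly in $z\in\R^n$. On $|z|\leq1$ the difference is $O(t^{-\gamma})$ for some $\gamma>0$. For $0\leq k<n$, the set
\[
\Sigma_k=\big\{y\in Y:\dim\{\xi\in\R^n:\xi\cdot\nabla Q_y\equiv0\}\leq k\big\}
\]
is contained in countably many $k$-dimensional Lipschitz graphs.
\end{thm}

We call $Q_y$ the \emph{profile} of $u$ at $y$. Outside $\Sigma_{n-1}$ it is a constant critical point of $W$, and $\Sigma_0$ is countable. When $n=3$, the sets $\Sigma_2\supset\Sigma_1\supset\Sigma_0$ correspond to the walls, strings, and monopoles of cosmology.

Our last theorem removes the boundedness hypothesis when $n\leq3$. We assume that there are $p>1$, $0\leq\kappa<\frac12$, and $c,C>0$ so that the following hold:
\begin{align*}
&|W''(u)|\leq C(1+|u|)^{p-1},\tag{A1}\\
&W(u)-\kappa\,u\cdot W'(u)\geq c|u|^{p+1}-C.\tag{A2}
\end{align*}
A defocusing power satisfies (A2) with $\kappa=0$, and a focusing power satisfies it with $\kappa>\frac1{p+1}$.

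\begin{thm}\label{thm:bounded}
Suppose that $n\leq3$ and that $W$ is smooth and satisfies \textup{(A1)} and \textup{(A2)}. Suppose further that either $(n-1)(p-1)\leq4$, or $\kappa=0$ and $(n-2)p<n+2$. Then every global solution of \eqref{eq:main} is bounded.
\end{thm}

Thus, for $\lambda>\frac94$, each solution of \eqref{eq:cubic} does exactly one of four things. It blows up in finite time, or it scatters, or it resolves into $J\geq1$ solitons and radiation, or $\cN(t)/t\to\infty$. Theorem~\ref{thm:profile} describes it in the last case as well. We do not classify the static solutions, and we do not treat data that are merely of finite energy.

The proofs use several ideas from earlier work. Our Lyapunov functional is the Killing energy inside the horizon. For the conformal mass and power, it is the functional of Antonini and Merle \cite{AM} and Merle and Zaag \cite{MZ} for blow-up on Minkowski space. As in that problem (see the survey \cite{Za}), it is dissipated only on the boundary. We overcome this with an observability estimate that allows arbitrary time-dependent potentials, Theorem~\ref{thm:obs}. It combines the red-shift effect \cite{DR,V2,Wa} with a Carleman estimate of the kind used by Ionescu and Klainerman \cite{IK} and Alexakis and Shao \cite{AS}. Unique continuation plays a similar role for damped waves in \cite{DLZ}. Uniqueness of the profile comes from the {\L}ojasiewicz--Simon inequality \cite{Si}, which Haraux and Jendoubi \cite{HJ} applied to damped waves. The sets $\Sigma_k$ are modeled on the strata of geometric measure theory \cite{Wh}. The proof of Theorem~\ref{thm:bounded} localizes the energy and virial argument of Cazenave \cite{Ca}, in the spirit of \cite{MZ}.

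Section~\ref{sec:spaces} describes the geometry near a point of infinity, and Section~\ref{sec:energy} contains the energy estimates. We prove the observability estimate in Section~\ref{sec:obs}. Sections~\ref{sec:convergence}, \ref{sec:resolution}, and \ref{sec:bounded} prove Theorems~\ref{thm:profile}, \ref{thm:resolution}, and \ref{thm:bounded}, respectively.

\subsection{Notation}

We write $h_\infty=h|_{x=0}$, and $B(y,r)$ for the balls of this metric. Each $T_yY$ is identified with $\R^n$ by an orthonormal frame. Constants are uniform in $y$ and in the frame unless a point $y$ has been fixed. Laplacians are nonnegative, and
\[
\Box_g=\pd_t^2+\big(n+\pd_t\log\sqrt{\det h}\big)\pd_t+e^{-2t}\Delta_h.
\]
In $\R^n$ we write $B_R=\{|z|\leq R\}$, $B=B_1$, $r=|z|$, and $\rho=1-r^2$. The space $C_b^\infty$ consists of smooth functions that are bounded with all their derivatives. We use freely the Sobolev, interpolation, and Moser inequalities on balls.

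\section{Asymptotically de Sitter spaces}\label{sec:spaces}

In this section we introduce the model at a point of infinity and discuss its static solutions.

\subsection{The model operator}

For $y\in Y$ we use the coordinates $(t,z)\mapsto(t,\exp_y(e^{-t}z))$ and set
\[
U_y(t,z)=u\big(t,\exp_y(e^{-t}z)\big).
\]
On functions of $(t,z)$, the symbol $\pd_t$ denotes the derivative at fixed $z$. The derivative at a fixed point of $Y$ is then $T=\pd_t+Z$. In normal coordinates $\eta$ at $y$ we have $h_{ij}=\delta_{ij}+O(x+|\eta|^2)$. On each ball $B_R$, for large $t$, we therefore have
\begin{equation}\label{eq:box}
\Box_g=T^2+(n+a^0)T-a^{ij}\pd_i\pd_j+a^j\pd_j.
\end{equation}
Here $a^{ij}-\delta^{ij}$, $a^0$, and $a^j$ are smooth functions of $(e^{-t},z)$ that vanish at $e^{-t}=0$. They are thus $O(e^{-t})$ with all derivatives. In the same sense $g=g_0+O(e^{-t})$, where
\[
g_0=-dt^2+|dz-z\,dt|^2
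\]
is the de Sitter metric. Its wave operator is the following:
\[
L=\pd_t^2+(2Z+n)\pd_t+L_0,\qquad L_0w=-\dvg(\nabla w-z\,Zw).
\]
In polar coordinates,
\begin{equation}\label{eq:polar}
L_0=-(1-r^2)\pd_r^2+\Big((n+1)r-\frac{n-1}r\Big)\pd_r+r^{-2}\Delta_{\Sph^{n-1}}.
\end{equation}

The vector field $\pd_t$ is a Killing field of $g_0$, and $r=1$ is its horizon. The associated energy is given by
\begin{gather*}
E[U]=\frac12\int_B|\pd_tU|^2\,dz+I(U),\\
I(U)=\int_B\Big(\tfrac12|\nabla U|^2-\tfrac12|ZU|^2+W(U)\Big)dz.
\end{gather*}
The field $\nabla w-z\,Zw$ is tangent to $\pd B$, and $w\cdot(2Z+n)w=\dvg(z|w|^2)$. Integration by parts then gives
\begin{equation}\label{eq:flux}
\frac d{dt}E[U]=-\int_{\pd B}|\pd_tU|^2+\int_B\big(LU+W'(U)\big)\cdot\pd_tU\,dz.
\end{equation}

\subsection{Static solutions}

The operator $L_0$ degenerates at $\pd B$, but the usual Wick rotation removes the degeneracy. Let $\Pi:\Sph^{n+1}\to B$ be the projection onto the first $n$ coordinates of $\R^{n+2}$. On the sphere, $\nabla z_i\cdot\nabla z_j=\delta_{ij}-z_iz_j$ and $\Delta z_i=(n+1)z_i$, and $\Pi$ pushes the volume measure forward to $2\pi\,dz$. If $v=U\circ\Pi$, it follows that
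\[
\Delta v=(L_0U)\circ\Pi,\qquad\int_{\Sph^{n+1}}\tfrac12|\nabla v|^2+W(v)=2\pi I(U).
\]
Simon's gradient inequality for analytic elliptic functionals on a closed manifold \cite[Theorem 3]{Si}, applied on $\Sph^{n+1}$, thus reads as follows.

\begin{lem}\label{lem:loj}
Suppose that $W$ is real-analytic and that $Q\in C^\infty(B)$ solves \eqref{eq:static}. There are $\theta\in(0,\frac12)$ and $C$ so that all smooth $U$ close to $Q$ in $C^3(B)$ satisfy
\[
|I(U)-I(Q)|^{1-\theta}\leq C\|L_0U+W'(U)\|_{L^2(B)}.
\]
\end{lem}

The next proposition supplies examples and is not used later.

\begin{prop}\label{prop:example}
Equation \eqref{eq:cubic} has a radial soliton for every $\lambda>5$.
\end{prop}

\begin{proof}
Radial functions on $B$ lift to $O(3)\times O(2)$-invariant functions on $\Sph^4$, for which $H^1\subset L^4$ is compact \cite{Di}. Let $\mathcal C$ be the cone of nonnegative, nonincreasing functions of $r$. The form $\mathfrak a(q,q)=\langle(L_0+\lambda)q,q\rangle$ attains its minimum $\mu$ on $\{q\in\mathcal C:\int_Bq^4=1\}$ at some $q$. Since $L_0(\frac35-r^2)=10(\frac35-r^2)$ and $10<2\lambda$, the second variation in this direction shows that $q$ is not constant.

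The operator $(L_0+\lambda)^{-1}$ preserves $\mathcal C$. Indeed, it preserves positivity, and if $(L_0+\lambda)v=f$ with $f\in\mathcal C$ smooth, then $\psi=v'$ satisfies
\[
-(1-r^2)\psi''+(6r-2r^{-1})\psi'+(4+2r^{-2}+\lambda)\psi\leq0,\qquad\psi(0)=0.
\]
This excludes a positive maximum of $\psi$ on $(0,1]$, and the general case follows by approximation. Hence $v=\mu(L_0+\lambda)^{-1}q^3$ lies in $\mathcal C$. Varying $q$ in the direction $v$ gives $\mathfrak a(q,v)\geq\mathfrak a(v,v)$, while $\mathfrak a(q,v)=\mu=\mathfrak a(q,q)$. Thus $\mathfrak a(q-v,q-v)\leq0$, so $v=q$ and $Q=\sqrt\mu\,q$ solves \eqref{eq:static} on $B$.

By elliptic regularity $Q$ is analytic on $\Sph^4$. It is an even function of $\arccos r$, so it continues analytically past $r=1$. Since $\int_B(\lambda Q-Q^3)=0$, we have $0\leq Q(1)<\sqrt\lambda$. For $s=\log r>0$ the equation reads
\[
(1-r^{-2})Q_{ss}+(3-r^{-2})Q_s+W'(Q)=0,\qquad W(Q)=\tfrac\lambda2Q^2-\tfrac14Q^4.
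\]
The derivative of $\frac12(1-r^{-2})Q_s^2+W(Q)$ is $-(3-2r^{-2})Q_s^2$. Therefore $Q$ stays in a compact subset of $(-\sqrt\lambda,\sqrt\lambda)$ and $Q_s\in L^2(ds)$. The equation bounds all $s$-derivatives of $Q$, so they tend to zero. Then $W'(Q)\to0$, and so $Q\to0$.
\end{proof}

\section{Energy estimates}\label{sec:energy}

In this section we show that bounded solutions have bounded derivatives and that locally small solutions decay.

\subsection{The red-shift estimate}

For a function $w(t,z)$ and a fixed radius $R$, we write
\[
[w]_k(t)=\|w(t)\|_{H^{k+1}(B_R)}+\|\pd_tw(t)\|_{H^k(B_R)}.
\]

\begin{lem}\label{lem:redshift}
Suppose that $P=L$ and $R\geq1$, or that $P=\Box_g$, $R>1$, and $s$ is large. If $k\geq1$ and $2k+2>n$, there are $c,C>0$ so that for $t\geq s$,
\begin{equation}\label{eq:redshift}
\begin{split}
[w]_k(t)\leq{}&Ce^{-c(t-s)}[w]_k(s)\\
&+C\int_s^te^{-c(t-t')}\big(\|Pw\|_{H^k(B_R)}+\|w\|_{L^2(B_R)}\big)\,dt'.
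\end{split}
\end{equation}
In addition, for $s\leq t\leq s+1$,
\begin{equation}\label{eq:basic}
[w]_0(t)\leq C[w]_0(s)+C\int_s^t\|Pw\|_{L^2(B_R)}\,dt'.
\end{equation}
\end{lem}

\begin{proof}
We treat $P=\Box_g$. For $P=L$ we have $a^{ij}=\delta^{ij}$, and the terms containing $e^{-t}$ are absent. For $|\beta|=k\geq0$, let $w_\beta=\pd_z^\beta w$ and $p_\beta=\pd_z^\beta Tw$. Since $\pd_z^\beta T=(T+k)\pd_z^\beta$, equation \eqref{eq:box} gives
\[
(T+k+1)\pd_jw_\beta=\pd_jp_\beta,\qquad(T+k+n)p_\beta=a^{ij}\pd_i\pd_jw_\beta+f_\beta,
\]
with $\|f_\beta\|_{L^2}\leq\|Pw\|_{H^k}+Ce^{-t}[w]_k$. Let $\mathbf e_\beta=|p_\beta|^2+a^{ij}\pd_iw_\beta\cdot\pd_jw_\beta$. Using $\pd_t\mathbf e_\beta=T\mathbf e_\beta-\dvg(z\mathbf e_\beta)+n\mathbf e_\beta$, we obtain
\begin{equation}\label{eq:density}
\begin{split}
\pd_t\mathbf e_\beta\leq{}&(n-2k-2+Ce^{-t})\mathbf e_\beta+2p_\beta\cdot f_\beta\\
&+\pd_i\big(2a^{ij}p_\beta\cdot\pd_jw_\beta-z_i\mathbf e_\beta\big).
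\end{split}
\end{equation}
The last term has nonpositive integral over $B_R$, because the matrix $(a^{ij})$ has norm at most $R^2$. Thus $\cE_k=\sum_{|\beta|=k}\int_{B_R}\mathbf e_\beta$ satisfies
\begin{equation}\label{eq:top}
\cE_k'\leq(n-2k-2)\cE_k+C\cE_k^{1/2}\big(\|Pw\|_{H^k}+e^{-t}[w]_k\big).
\end{equation}
Taking $k=0$ and adding $\|w\|_{L^2}^2$ proves \eqref{eq:basic}.

Now let $k\geq1$. Multiplying \eqref{eq:box} by $Tw$ gives the following, with unmarked norms in $L^2(B_R)$:
\[
\tfrac d{dt}\|Tw\|^2\leq(-n+Ce^{-t})\|Tw\|^2+C\|Tw\|\big(\|w\|_{H^2}+\|Pw\|\big).
\]
We also have $\|w\|_{H^2}\leq C(\cE_k^{1/2}+\|w\|)$ and $\frac d{dt}\|w\|^2\leq2\|w\|[w]_k$. The quantity $\cF=\cE_k+\epsilon\|Tw\|^2+\|w\|^2$ is comparable to $[w]_k^2$. If $2k+2>n$, $\epsilon$ is small, and $t$ is large, these inequalities give
\[
\cF'\leq-2c\cF+C\cF^{1/2}\big(\|Pw\|_{H^k}+\|w\|\big).
\]
Integrating proves \eqref{eq:redshift}.
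\end{proof}

\begin{prop}\label{prop:bounds}
If $u$ is a bounded solution, there are constants $C_{\beta i}$ so that for each $R$ and all sufficiently large $t$,
\begin{equation}\label{eq:bounds}
|\pd_z^\beta T^iU_y(t,z)|\leq C_{\beta i},\qquad y\in Y,\ |z|\leq R.
\end{equation}
In particular $LU_y+W'(U_y)=O(e^{-t})$ on $B_R$, with all derivatives.
\end{prop}

\begin{proof}
We apply \eqref{eq:redshift} on $B_2$. Since $U_y$ is bounded,
\[
\|W'(U_y)\|_{H^k}\leq C(1+\|U_y\|_{H^k})\leq\epsilon[U_y]_k+C_\epsilon .
\]
Taking the supremum over $[s,t]$ and absorbing the first term shows that $[U_y]_k$ is bounded for every large $k$. The equation then bounds the higher time derivatives. Evaluating at $z=0$ gives $|\nabla_{h_\infty}^j\pd_t^iu|\leq C_{ij}e^{jt}$ on $Y$, which implies \eqref{eq:bounds}. The last statement follows from \eqref{eq:box}.
\end{proof}

\subsection{Small solutions}

We also need coordinates whose scale is frozen at a large time $s$. For $\tau\geq-1$ and $|\zeta|\leq10$, let
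\begin{equation}\label{eq:comoving}
\tilde u(\tau,\zeta)=u\big(s+\tau,\exp_y(e^{-s}\zeta)\big).
\end{equation}
This function satisfies an equation of the following form:
\begin{equation}\label{eq:comoving-eq}
\tilde u_{\tau\tau}+(n+\tilde a^0)\tilde u_\tau-e^{-2\tau}\big(\tilde a^{ij}\pd_i\pd_j+\tilde a^j\pd_j\big)\tilde u+W'(\tilde u)=0.
\end{equation}
Here $\tilde a^{ij}-\delta^{ij}$ and $\tilde a^j$ are $O(e^{-s})$, while $\tilde a^0$ and $\pd_\tau\tilde a^{ij}$ are $O(e^{-s-\tau})$, with all derivatives. If $Q$ is static and $z_0\in\R^n$, then
\begin{equation}\label{eq:comoving-Q}
\tilde u(\tau,\zeta)=Q\big(e^\tau(z_0+\zeta)\big)
\end{equation}
solves \eqref{eq:comoving-eq} with $\tilde a^{ij}=\delta^{ij}$ and $\tilde a^0=\tilde a^j=0$. Its Cauchy data at $\tau=0$ are $(Q,ZQ)(z_0+\zeta)$.

Suppose now that $W'(0)=0$ and $W''(0)=\lambda\operatorname{Id}$ with $\lambda>0$. We fix $\alpha\in(0,\frac n2]$ with $\mu=\lambda-n\alpha+\alpha^2>0$. If $\lambda>\frac{n^2}4$ we take $\alpha=\frac n2$, so that $\mu=\nu^2$. The next lemma is a local, higher-order version of the conjugated energy estimate in \cite{B2}.

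\begin{lem}\label{lem:small}
There is $\epsilon_*>0$ with the following property. Suppose that $\tilde u$ is given by \eqref{eq:comoving} with $s$ large, or by \eqref{eq:comoving-Q}, and that $\|(\tilde u,\tilde u_\tau)(0)\|_{C^{n+1}(B_{10})}\leq\epsilon_*$. Then, as long as the solution exists, $v=e^{\alpha\tau}\tilde u$ satisfies
\[
\|(v,v_\tau)(\tau)\|_{H^k(B_8)}\leq C_k\|(\tilde u,\tilde u_\tau)(0)\|_{H^{k+1}(B_{10})},\qquad\tau\geq0,\ k\geq0.
\]
If the solution is global and $\lambda>\frac{n^2}4$, there is $\tilde b\in C^\infty(B_8)$ so that $v-\Re(e^{i\nu\tau}\tilde b)$ and its $\tau$-derivative are $O(e^{-\tau/2})$ in every $C^k(B_8)$. The implied constants and the norms of $\tilde b$ depend only on bounds for the derivatives of the data.
\end{lem}

\begin{proof}
Let $N(u)=W'(u)-\lambda u$, which vanishes to second order at $0$. Then
\begin{equation}\label{eq:v}
\begin{split}
&v_{\tau\tau}+(n-2\alpha)v_\tau+\mu v-e^{-2\tau}\big(\tilde a^{ij}\pd_i\pd_j+\tilde a^j\pd_j\big)v\\
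&\qquad=-\tilde a^0(v_\tau-\alpha v)-e^{\alpha\tau}N(\tilde u).
\end{split}
\end{equation}
Set $\mathbf g[v]=|v_\tau|^2+e^{-2\tau}\tilde a^{ij}\pd_iv\cdot\pd_jv+\mu|v|^2$ and
\[
\cG_k(\tau)=\sum_{|\beta|\leq k}\int_{|\zeta|\leq8+2e^{-\tau}}\mathbf g[\pd^\beta v]\,d\zeta .
\]
The boundary moves inward at about twice the speed of light, so it contributes a nonpositive term to $\cG_k'$. So do the damping $n-2\alpha$ and the derivative of $e^{-2\tau}$. While $|\tilde u|\leq1$, we have $\|N(\tilde u)\|_{H^k}\leq C_k\|\tilde u\|_{L^\infty}\|\tilde u\|_{H^k}$ on this ball. Hence
\[
\cG_k'\leq C_k\big(e^{-\tau}+\|\tilde u\|_{L^\infty}\big)\cG_k,\qquad\|\tilde u\|_{L^\infty}\leq Ce^{-\alpha\tau}\cG_n^{1/2}.
\]
A continuity argument gives $\cG_n\leq C\epsilon_*^2$, and Gronwall's inequality then gives $\cG_k(\tau)\leq C_k\cG_k(0)$ for all $k$. If $\alpha=\frac n2$, equation \eqref{eq:v} now says that $v_{\tau\tau}+\nu^2v=O(e^{-\tau/2})$ in every $C^k(B_8)$. Variation of constants proves the last claim.
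\end{proof}

\section{Observability from the horizon}\label{sec:obs}

In this section we show that a solution of a linear equation on de Sitter space is controlled by its values on the horizon. The potential may be large and may depend on time.

\begin{thm}\label{thm:obs}
Let $V\in C_b^\infty(\R\times B)$ be matrix-valued. For every sufficiently large $k$ there is $C$ so that
\begin{equation}\label{eq:obs}
\|w\|_{H^{k+1}(\R\times B)}\leq C\big(\|(L+V)w\|_{H^k(\R\times B)}+\|w\|_{L^2(\R\times\pd B)}\big)
\end{equation}
for all $w\in C^\infty(\R\times B)$ with compact support in $t$.
\end{thm}

We start with a Carleman estimate.

\begin{lem}\label{lem:carleman}
There is $C$ so that for all large $\sigma$ and all $w\in C_c^\infty(\R\times\{r<1\})$,
\[
\sigma^2\iint\rho^{-\sigma}|w|^2\,dz\,dt\leq C\iint\rho^{1-\sigma}\big|\big(L+\tfrac{n^2-1}4\big)w\big|^2\,dz\,dt.
\]
\end{lem}

\begin{proof}
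We may assume that $w$ is scalar. Let $\hat t=t-\frac12\log\rho$ and $r=\tanh r_*$. Then $g_0=\rho(-d\hat t^2+g_H)$, where $g_H=dr_*^2+\sinh^2r_*\,d\omega^2$ is the hyperbolic metric, with volume form $\rho^{-(n+1)/2}dz$. Conformal covariance gives
\[
\hat P\big(\rho^{\frac{n-1}4}w\big)=\rho^{\frac{n+3}4}\big(L+\tfrac{n^2-1}4\big)w,\qquad\hat P=\pd_{\hat t}^2+\Delta_H-\tfrac{(n-1)^2}4.
\]
In the rest of this proof, gradients refer to $g_H$ and integrals to $d\hat t\,dg_H$. Set $\phi=-\frac\sigma2\log\rho=\sigma\log\cosh r_*$ and $v=e^\phi\rho^{(n-1)/4}w$. The claim becomes
\[
\sigma^2\int\rho v^2\leq C\|e^\phi\hat Pe^{-\phi}v\|^2 .
\]

We have $|\nabla\phi|=\sigma r$. The Hessian of $\phi$ has eigenvalue $\sigma\rho$ in the radial direction and $\sigma$ in the others, so $\nabla^2\phi\geq\sigma\rho\,g_H$. The function $D=\dvg\nabla\phi=\sigma(\rho+n-1)$ satisfies $|\Delta_HD|\leq C\sigma\rho$. The symmetric and antisymmetric parts of $e^\phi\hat Pe^{-\phi}$ are $P_+=\hat P-|\nabla\phi|^2$ and $P_-=2\nabla\phi\cdot\nabla+D$. Since $P_-$ commutes with $\pd_{\hat t}$, integration by parts gives
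\begin{align*}
\|e^\phi\hat Pe^{-\phi}v\|^2&\geq2\langle P_+v,P_-v\rangle\\
&=\int4\nabla^2\phi(\nabla v,\nabla v)+4\nabla^2\phi(\nabla\phi,\nabla\phi)v^2+(\Delta_HD)v^2\\
&\geq4\sigma\mathcal J-C\sigma\int\rho v^2,
\end{align*}
where $\mathcal J=\int\rho(|\nabla v|^2+\sigma^2r^2v^2)$. Finally, $\dvg(\rho\nabla\phi)=\sigma\rho(n-3r^2)$, so
\[
0\leq\int\rho|\nabla v+v\nabla\phi|^2=\mathcal J-\sigma\int\rho(n-3r^2)v^2\leq\Big(1+\frac3\sigma\Big)\mathcal J-n\sigma\int\rho v^2.
\]
Thus $\mathcal J\geq\frac{n\sigma}2\int\rho v^2$ for $\sigma\geq3$, which finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obs}]
Let $F=(L+V)w$. We take $\sigma=2l$ in Lemma~\ref{lem:carleman}, with the integer $l$ so large that the potential $V-\frac{n^2-1}4$ can be absorbed. This gives
\begin{equation}\label{eq:carleman}
\|f\|_{L^2(\R\times B)}\leq C\|\rho^{-l}(L+V)f\|_{L^2(\R\times B)}
\end{equation}
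for $f\in C_c^\infty(\R\times\{r<1\})$. By cutting off at $\rho\sim\epsilon$ and letting $\epsilon\to0$, we extend \eqref{eq:carleman} to all smooth $f=O(\rho^{l+2})$ with compact support in $t$.

We next estimate the Taylor coefficients $w_j=\pd_r^jw|_{r=1}$. We apply $\pd_r^j$ to the equation and set $r=1$. By \eqref{eq:polar}, the term $w_{j+2}$ drops out, leaving
\[
2(\pd_t+j+1)w_{j+1}=\pd_r^jF|_{r=1}+\sum_{i\leq j}D_{ij}w_i .
\]
Here the $D_{ij}$ are differential operators of order at most two on $\R\times\pd B$ with $C_b^\infty$ coefficients. The operator $\pd_t+j+1$ has a bounded inverse on every $H^s(\R\times\pd B)$. By induction and the trace theorem, for all large $k$ we have
\[
\sum_{j\leq l+1}\|w_j\|_{H^{l+2}}\leq C\mathcal D,\qquad\mathcal D=\|F\|_{H^k(\R\times B)}+\|w_0\|_{H^k(\R\times\pd B)}.
\]
Let $w^\flat=\chi(r)\sum_{j\leq l+1}w_j(r-1)^j/j!$, where $\chi=1$ near $r=1$ and $\chi=0$ near $r=0$. Then $\|w^\flat\|_{H^{l+2}}\leq C\mathcal D$, and $f=w-w^\flat$ is $O(\rho^{l+2})$. The function $(L+V)f$ is $O(\rho^l)$, so Hardy's inequality gives
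\[
\|\rho^{-l}(L+V)f\|_{L^2}\leq C\|F-(L+V)w^\flat\|_{H^l}\leq C\mathcal D.
\]
It now follows from \eqref{eq:carleman} that $\|w\|_{L^2(\R\times B)}\leq C\mathcal D$.

Finally, we apply \eqref{eq:redshift} with $P=L$, $R=1$, and $s\to-\infty$, and take the $L^2$ norm in $t$. Higher time derivatives are estimated from the form of $L$. With norms over $\R\times B$, this yields
\[
\|w\|_{H^{k+1}}\leq C\big(\|Lw\|_{H^k}+\|w\|_{L^2}\big)\leq C\big(\|F\|_{H^k}+\|w\|_{H^k}\big).
\]
By interpolation we may replace $\|w\|_{H^k}$ with $\|w\|_{L^2}$, so $\|w\|_{H^{k+1}}\leq C\mathcal D$. Interpolation and the trace theorem also give $\|w_0\|_{H^k}\leq\epsilon\|w\|_{H^{k+1}}+C_\epsilon\|w_0\|_{L^2}$. Absorbing the first term proves \eqref{eq:obs}.
\end{proof}

We use the theorem through two corollaries.

\begin{cor}\label{cor:weighted}
For $V$ as above, there are $k$, $C$, and $\delta\in(0,\frac12)$ so that for all $w\in C_b^\infty(\R\times B)$ and $s\in\R$,
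\begin{multline*}
\sup_{z\in B}\big(|w|+|\nabla_{t,z}w|\big)^2(s,z)\\
\leq C\int_\R e^{-2\delta|t-s|}\Big(\sum_{|\beta|\leq k}\int_B|\pd_{t,z}^\beta(L+V)w|^2+\int_{\pd B}|w|^2\Big)dt.
\end{multline*}
\end{cor}

\begin{proof}
Let $\psi=1/\cosh(\delta(t-s))$. By approximation, \eqref{eq:obs} applies to $\psi w$. The coefficients of the first-order operator $[L,\psi]\psi^{-1}$ are $O(\delta)$ in $C^k$, so the commutator is absorbed for small $\delta$. Sobolev embedding finishes the proof.
\end{proof}

\begin{cor}\label{cor:unique}
Suppose that $w$ and $V$ lie in $C_b^\infty(\R\times B_R)$ for every $R$. If $(L+V)w=0$ on $\R\times\R^n$ and $w=0$ on $\R\times\pd B$, then $w\equiv0$.
\end{cor}

\begin{proof}
Corollary~\ref{cor:weighted} gives $w=0$ on $\R\times B$. Fix $R>0$, and let $\cE(t)$ be the integral of $|Tw|^2+|\nabla w|^2+|w|^2$ over $|z|\leq1+Re^t$. By Taylor's theorem, $\cE(t)=O(e^{Nt})$ for every $N$ as $t\to-\infty$. We differentiate using \eqref{eq:density} with $\beta=0$. The boundary term is the integral of $2Tw\cdot\pd_rw-|Tw|^2-|\nabla w|^2-|w|^2\leq0$. Thus $\cE'\leq C\cE$ on each half-line $t\leq t_1$, and so $\cE\equiv0$. As $R$ is arbitrary, $w\equiv0$.
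\end{proof}

\section{Convergence to static solutions}\label{sec:convergence}

In this section we prove Theorem~\ref{thm:profile}.

\subsection{Existence of the profile}

Let $\Phi_y(t)=\int_{\pd B}|\pd_tU_y|^2$. By \eqref{eq:flux} and Proposition~\ref{prop:bounds}, $E[U_y]$ is bounded and has derivative $-\Phi_y+O(e^{-t})$. It therefore has a limit $\Theta(y)$, and
\begin{equation}\label{eq:monotone}
0\leq\Psi_y(t):=\int_t^\infty\Phi_y\,dt'=E[U_y](t)-\Theta(y)+O(e^{-t}),
\end{equation}
uniformly in $y$. We now fix $y$ and drop it from the notation. Set
\[
a(t)=\sup_B\big(|\pd_tU|+|\nabla_{t,z}\pd_tU|\big).
\]
Since $\pd_t$ commutes with $L$, we have $(L+W''(U))\pd_tU=O(e^{-t})$ with all derivatives. We cut off $\pd_tU$ and $W''(U)$ to large times $t\geq t_1$ and apply Corollary~\ref{cor:weighted}. For large $s$ this gives
\[
a(s)^2\leq C\int_{t_1}^\infty e^{-2\delta|t-s|}\Phi(t)\,dt+Ce^{-2\delta s}.
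\]
As $\Phi$ is integrable, it follows that $a(t)\to0$ and that
\begin{equation}\label{eq:a}
\int_{2t}^\infty a(s)^2\,ds\leq C\Psi(t)+Ce^{-\delta t}.
\end{equation}
The equation also gives
\begin{equation}\label{eq:gradient}
\|L_0U+W'(U)\|_{L^2(B)}\leq C\big(a(t)+e^{-t}\big).
\end{equation}

The limit points of $U(t)$ in $C^\infty(B)$ form a compact set. Each of them solves \eqref{eq:static} and has $I=\Theta$. We cover this set by finitely many of the neighborhoods in Lemma~\ref{lem:loj} and let $\theta$ be the smallest of their exponents. By \eqref{eq:gradient},
\[
|I(U(t))-\Theta|^{1-\theta}\leq C(a(t)+e^{-t})
\]
for all large $t$. Since $|E[U]-I(U)|\leq Ca^2$, equation \eqref{eq:monotone} yields $\Psi^{2-2\theta}\leq C(a^2+e^{-t})$. We integrate this over $[2t,3t]$, using \eqref{eq:a} and the monotonicity of $\Psi$:
\[
t\,\Psi(3t)^{2-2\theta}\leq C\Psi(t)+Ce^{-\delta t}.
\]
A bound $\Psi=O(t^{-\sigma})$ thus improves to the same bound with $\sigma$ replaced by $(\sigma+1)/(2-2\theta)$. Starting from $\sigma=0$, these exponents converge to $1/(1-2\theta)>1$. After finitely many steps we have $\Psi=O(t^{-1-2\gamma})$ with $\gamma>0$. By \eqref{eq:a} and the Cauchy--Schwarz inequality, $\int_t^{2t}a\leq Ct^{-\gamma}$. Summing over dyadic intervals gives $\int_t^\infty a\leq Ct^{-\gamma}$. Hence $U(t)$ converges on $B$ at the stated rate.

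It remains to pass beyond the horizon. By Proposition~\ref{prop:bounds}, any sequence of translates $U(\cdot+t_j)$ with $t_j\to\infty$ has a subsequence converging in $C^\infty_{\mathrm{loc}}(\R\times\R^n)$. The limit solves $L\tilde U+W'(\tilde U)=0$ and lies in $C_b^\infty(\R\times B_R)$ for every $R$. Any two such limits agree on $\R\times B$, so they agree everywhere by Corollary~\ref{cor:unique} applied to their difference. The limit is therefore unique. Its time translates are also limits, so it is independent of $t$. This defines $Q_y$. By \eqref{eq:bounds}, it satisfies
\begin{equation}\label{eq:Q-bounds}
|\pd^\beta Z^iQ_y|\leq C_{\beta i}\quad\text{on }\R^n .
\end{equation}

\subsection{Rectifiability}

By \eqref{eq:Q-bounds}, the closure of $\{Q_y|_B:y\in Y\}$ is a compact set of solutions of \eqref{eq:static} in $C^\infty(B)$. Lemma~\ref{lem:loj} shows that $I$ is locally constant on it. Hence $\Theta(y)=I(Q_y)$ takes finitely many values. It suffices to treat the intersection $\Sigma'$ of $\Sigma_k$ with one level set of $\Theta$.

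Suppose that $y\in\Sigma'$ and $y_j=\exp_y(e^{-t_j}\xi_j)\in\Sigma'$, where $t_j\to\infty$ and the unit vectors $\xi_j$ converge to $\xi$. We claim that $\xi\cdot\nabla Q_y\equiv0$. Choose frames at $y_j$ converging to the frame at $y$. The convergence of $U_y$ and the bounds \eqref{eq:bounds} show that
\[
U_{y_j}(t_j+t,z)\to\tilde U(t,z)=Q_y(z+e^t\xi)\quad\text{in }C^\infty_{\mathrm{loc}}(\R\times\R^n).
\]
The limit solves $L\tilde U+W'(\tilde U)=0$ and lies in each $C_b^\infty(\R\times B_R)$. Since $\Theta(y_j)=\Theta(y)$, equation \eqref{eq:monotone} gives $E[\tilde U](t)\geq\Theta(y)$ for all $t$. On the other hand, $E[\tilde U]$ is nonincreasing and tends to $I(Q_y)=\Theta(y)$ as $t\to-\infty$. It is therefore constant, and \eqref{eq:flux} shows that $\pd_t\tilde U$ vanishes on $\R\times\pd B$. Corollary~\ref{cor:unique} gives $\pd_t\tilde U\equiv0$, which is the claim.

We now work in a coordinate chart. At each $y\in\Sigma'$, all limits of secant directions of $\Sigma'$ lie in a subspace of dimension at most $k$. Some projection $\pi$ onto $k$ of the coordinates is injective on this subspace. There is then an integer $N$ so that
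\[
|y'-y|\leq N|\pi(y'-y)|\quad\text{whenever }y'\in\Sigma'\text{ and }|y'-y|<1/N.
\]
We sort the points of $\Sigma'$ according to $(\pi,N)$ and cut each class into countably many pieces of diameter less than $1/N$. Each piece lies on a Lipschitz graph over the range of $\pi$. This proves Theorem~\ref{thm:profile}.\qed

\section{Soliton resolution}\label{sec:resolution}

In this section we prove Theorem~\ref{thm:resolution}. Let $W$ and $u$ be as in that theorem, and write
\[
\Sigma=\{y\in Y:Q_y\not\equiv0\},\qquad A=|u|+|\pd_tu|,\qquad A_Q=|Q|+|ZQ|.
\]
Theorem~\ref{thm:profile} gives $A(t,\exp_y(e^{-t}z))\to A_{Q_y}(z)$. By \eqref{eq:bounds} and interpolation, there is $\epsilon_0>0$ so that Lemma~\ref{lem:small} applies, with uniform constants, in the following two situations:
\begin{itemize}
\item at $(s,y)$, if $s$ is large and $A(s,\cdot)\leq\epsilon_0$ on $B(y,10e^{-s})$;
\item at $z_0$, if $Q$ is a static solution obeying \eqref{eq:Q-bounds} and $A_Q\leq\epsilon_0$ on $z_0+B_{10}$.
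\end{itemize}

\subsection{Counting solitons}

We first show that a point at which the solution is not small leaves a definite amount of energy nearby at all later times.

\begin{lem}\label{lem:persist}
Suppose that $\lambda>\frac{n^2}4$. For each $\eta\in(0,\epsilon_0]$ there is $c(\eta)>0$ so that if $s$ is large and $A(s,y)\geq\eta$, then
\[
\int_{B(y,10e^{-s})}A(t,\cdot)^2\,dk_t\geq c(\eta)\qquad\text{for all }t\geq s.
\]
\end{lem}

\begin{proof}
Fix $t$ and let $y^0=y$. Given $y^i$, if $s+i+1\leq t$ and $A(s+i+1,\cdot)>\epsilon_0$ at some point of $B(y^i,10e^{-s-i-1})$, we call that point $y^{i+1}$. The process stops at some $i$. Then $A(s+i,y^i)\geq\eta$ and $d(y,y^i)\leq6e^{-s}$.

Define $\tilde u$ by \eqref{eq:comoving} at $(s+i+1,y^i)$, and let $v=e^{n\tau/2}\tilde u$ and $\tau_*=t-s-i-1$. Either $\tau_*<0$, or Lemma~\ref{lem:small} applies. Using \eqref{eq:bounds} for $\tau\leq0$, we see in both cases that $(v,v_\tau)$ is uniformly bounded in every $C^k(B_8)$ for $-1\leq\tau\leq\tau_*$. The right side of \eqref{eq:v} is then a linear combination of $v$ and $v_\tau$ with matrix coefficients that are $O(e^{-\tau/2})$ in $C^1(B_8)$.

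Let $\cG(\tau)$ be the integral of $\mathbf g[v]$ over $|\zeta|\leq8-2e^{-\tau}$. This ball expands faster than light, so the boundary term in $\cG'$ is nonnegative, and
\[
\cG'\geq-(2+Ce^{-\tau/2})\cG.
\]
The derivative bounds and $A(s+i,y^i)\geq\eta$ bound $\cG(-1)$ from below. It follows that
\[
M(\tau):=\big(\|v_\tau\|_{H^1(B_8)}^2+\nu^2\|v\|_{H^1(B_8)}^2\big)^{1/2}\geq c_1e^{-\tau},
\]
with $c_1$ depending on $\eta$. We now regard \eqref{eq:v} as an ordinary differential equation in $H^1(B_8)$, using the $C^3$ bound for the spatial derivatives. This gives $M'\geq-Ce^{-\tau/2}M-Ce^{-2\tau}$. For $\tau_1\leq\tau\leq\tau_*$ we obtain
\[
M(\tau)\geq c_2M(\tau_1)-Ce^{-2\tau_1}\geq c_1c_2e^{-\tau_1}-Ce^{-2\tau_1}.
\]
We fix $\tau_1$, depending on $\eta$, so that the right side is positive. Whether or not $\tau_*\geq\tau_1$, we have bounded $M(\tau_*)$ from below. Interpolating with the $H^2$ bound gives a lower bound for $\|(v,v_\tau)(\tau_*)\|_{L^2(B_8)}$. Finally, $dk_t$ is comparable to $e^{n\tau_*}d\zeta$, and $B_8$ corresponds to a subset of $B(y,10e^{-s})$.
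\end{proof}

\begin{prop}\label{prop:finite}
Suppose that $\lambda>\frac{n^2}4$ and $\liminf\cN(t)/t<\infty$, or that the hypothesis of Theorem~\ref{thm:resolution}\textup{(ii)} holds. Then $\Sigma$ is finite and $Q_y$ is a soliton for every $y\in\Sigma$.
\end{prop}

\begin{proof}
Let $\mathcal S$ be the closure of $\{Q_y:y\in\Sigma\}$ in $C^\infty_{\mathrm{loc}}(\R^n)$, which is compact. If $A_{Q_y}\leq\epsilon_0$ on $B_{10}$, Lemma~\ref{lem:small} gives $|Q_y|\leq Ce^{-\alpha\tau}$ on $B_{8e^\tau}$ for all $\tau\geq0$, so $Q_y\equiv0$. Hence no element of $\mathcal S$ vanishes identically on $B_{10}$.

Assume first the hypothesis of (ii). By compactness, $\|Q\|_{L^q(B_{10})}\geq c>0$ on $\mathcal S$. Each point of $\Sigma$ thus contributes a fixed amount to $\liminf\|u(t)\|^q_{L^q(dk_t)}$, so $\Sigma$ is finite. Fatou's lemma gives $Q_y\in L^q(\R^n)$. As $\nabla Q_y$ is bounded, $Q_y\to0$ at infinity. Interpolation with \eqref{eq:Q-bounds}, first in the variable $\log r$ and then in $z$, shows that $Q_y$ is a soliton.

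Now assume the first hypothesis. We claim that for $Q\in\mathcal S$, the function $A_Q$ does not vanish identically on $|z|=30$. By \eqref{eq:polar}, the static equation is a wave equation in $r>1$, with $r$ as time. Vanishing Cauchy data would give $Q=0$ for $r\geq1$, and then $Q\equiv0$ by Corollary~\ref{cor:unique}. This proves the claim. By compactness there is $\eta\in(0,\epsilon_0]$ with $\max_{|z|=30}A_Q\geq2\eta$ for all $Q\in\mathcal S$.

Let $y\in\Sigma$. For every large integer $s$, there is a point at distance $30e^{-s}$ from $y$ at which $A(s,\cdot)\geq\eta$. By Lemma~\ref{lem:persist}, the annulus $20e^{-s}\leq d(y,\cdot)\leq40e^{-s}$ carries a fixed amount of energy at every time $t\geq s$. These annuli are disjoint. For every neighborhood $\Omega$ of $y$ we therefore have
\begin{equation}\label{eq:lower}
\liminf_{t\to\infty}\frac1t\int_\Omega A^2\,dk_t\geq c(\eta).
\end{equation}
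Since $\int_YA^2\,dk_t\leq C\cN(t)$, the set $\Sigma$ is finite.

It remains to show that $Q=Q_y$ decays. Suppose that there is a unit vector $\omega$ so that $A_Q>\epsilon_0$ somewhere in $r\omega+B_{10}$ for every $r>0$. Given an integer $K$, we choose such a point $z_i$ for $r=50(K+i)$, $1\leq i\leq K$. For large integers $s$, Lemma~\ref{lem:persist} applies with $\eta=\epsilon_0$ at the $K$ points $\exp_y(e^{-s}z_i)$. The resulting balls are disjoint and lie in the annulus
\[
(50K+30)e^{-s}\leq d(y,\cdot)\leq(100K+20)e^{-s}.
\]
These annuli are again disjoint, so $\liminf\cN(t)/t\geq cK$ with $c$ independent of $K$. This is a contradiction. For every $\omega$, Lemma~\ref{lem:small} thus applies to $Q$ at some point $r\omega$, and shows that $A_Q\to0$ in a conic neighborhood of $\omega$. Compactness of the sphere and interpolation with \eqref{eq:Q-bounds} finish the proof.
\end{proof}

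\subsection{The decomposition}

\begin{prop}\label{prop:decomp}
Suppose that $\Sigma=\{y_1,\dots,y_J\}$ and that each $Q_j=Q_{y_j}$ is a soliton. Then $\sup_Y|u-\sum S_j|\to0$. If $\lambda>\frac{n^2}4$, then $\cN(t)/t\to\sum\ell(Q_j)$ and all the conclusions of Theorem~\ref{thm:resolution}\textup{(i)} hold.
\end{prop}

\begin{proof}
Choose $R\geq20$ so that $A_{Q_j}\leq\epsilon_0/2$ for $|z|\geq R-10$. If $d_*(y)$ is small and positive, Theorem~\ref{thm:profile} shows that Lemma~\ref{lem:small} applies at $(s,y)$ with $e^sd_*(y)=R$. For this choice, $e^\tau=e^td_*(y)/R$. The remaining points of $Y\setminus\Sigma$ form a compact set on which $Q_y=0$, and finitely many applications of the lemma cover it. For large $t$ we obtain
\begin{equation}\label{eq:outer}
|u|\leq C(e^td_*)^{-\alpha}\quad\text{where }e^td_*\geq R.
\end{equation}
Applying the lemma to $Q_j$ at the points $|z_0|=R$ shows that each $S_j$ obeys \eqref{eq:outer} as well. Let $w=u-\sum S_j$. For each fixed $R'$, Theorem~\ref{thm:profile} gives
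\begin{equation}\label{eq:inner}
\sup_{e^td_*\leq R'}\big(|w|+|\pd_tw|+|\nabla w|_{k_t}\big)\to0.
\end{equation}
Together these prove that $\sup_Y|w|\to0$.

Now let $\lambda>\frac{n^2}4$. The same applications of Lemma~\ref{lem:small} give expansions of $u$ and of the $S_j$. Their leading coefficients are unique, so they patch together. We obtain $b\in C^\infty(Y\setminus\Sigma)$ with $|\nabla^k_{h_\infty}b|\leq C_kd_*^{-k-n/2}$, so that $w_1=w-\Re(e^{(i\nu-n/2)t}b)$ satisfies
\begin{equation}\label{eq:error}
|w_1|+|\pd_tw_1|+|\nabla w_1|_{k_t}\leq C(e^td_*)^{-\frac{n+1}2}\quad\text{where }e^td_*\geq R.
\end{equation}
We compare \eqref{eq:inner} and \eqref{eq:error} on the set $e^td_*=R'$. Since $\nu\neq0$, this gives $\limsup_{d_*\to0}d_*^{n/2}|b|\leq C(R')^{-1/2}$ for every $R'\geq R$. Hence $b=o(d_*^{-n/2})$, and $\nabla b=o(d_*^{-1-n/2})$ by interpolation.

Define $\varepsilon$ by \eqref{eq:resolution}. The region $e^td_*\leq R'$ has bounded $k_t$-volume. The energy of $\varepsilon$ there tends to zero, by \eqref{eq:inner} and the bounds on $b$. By \eqref{eq:error}, its energy in the complement is at most $C/R'+Ce^{-t}$. Thus $\|(\varepsilon,\pd_t\varepsilon)\|_{H_E(t)}\to0$.

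Finally, the bounds on $b$ show that the radiation term has energy $o(t)$. The expansion of $Q_j$ has the following form, and may be differentiated once with $Z$:
\[
Q_j(r\omega)=\Re\big(r^{i\nu-n/2}b_j(\omega)\big)+O\big(r^{-\frac{n+1}2}\big).
\]
Also $\nabla Q_j=O(r^{-1-n/2})$ and $|i\nu-\frac n2|^2=\lambda$. Integrating in polar coordinates, we find that $\ell(Q_j)=\frac\lambda2\|b_j\|^2_{L^2(\Sph^{n-1})}$ and that $S_j$ has energy $\ell(Q_j)t+O(1)$. Hence $\cN(t)/t\to\sum\ell(Q_j)$. The same computation near $y_j$ gives $\ell(Q_j)>0$ by \eqref{eq:lower}, whose proof did not use the growth of $\cN$.
\end{proof}

Propositions~\ref{prop:finite} and \ref{prop:decomp} prove parts (i) and (ii) of Theorem~\ref{thm:resolution}.

\begin{remark}
Suppose that $u\cdot W'(u)>0$ for $u\neq0$. Multiplying \eqref{eq:static} by $Q$ and integrating over $B$ shows that $Q=0$ on $B$, so $\Sigma$ is empty by Corollary~\ref{cor:unique}. In view of Theorem~\ref{thm:bounded}, every global solution of the defocusing cubic equation with $n=3$ and $\lambda>\frac94$ therefore scatters. This is the model case of the equation treated for small data in \cite{B2}.
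\end{remark}

\subsection{Prescribing the solitons}

We now prove the converse. We construct a formal solution and correct it by solving backward from infinity, as in Merle's construction \cite{Me}.

\begin{lem}\label{lem:local}
Let $Q$ be static, $y\in Y$, and $R>1$. For some $t_1$ there is a solution $U$ of \eqref{eq:main} on $\{t\geq t_1,\ |z|\leq R\}$ so that $U-Q=O(e^{-t/2})$ with all derivatives.
\end{lem}

\begin{proof}
We work on $B_{R+2}$, with $V=W''(Q)$. The lateral boundary is spacelike and outgoing. The equation $(L+V)w=0$ thus defines a strongly continuous semigroup $e^{tG}$ on each space $\mathcal H^k=H^{k+1}\times H^k$. By \eqref{eq:top},
\[
\|e^{tG}\phi\|_{\mathcal H^k}\leq Ce^{(\frac n2-k-1)t}\|\phi\|_{\mathcal H^k}+C_t\|\phi\|_{\mathcal H^{k-1}}.
\]
Since $\mathcal H^k\subset\mathcal H^{k-1}$ is compact, Hennion's theorem \cite{He} bounds the essential spectral radius of $e^{tG}$ by $e^{(n/2-k-1)t}$. Hence $(\sigma-G)^{-1}$ is meromorphic in $\Re\sigma>\frac n2-k-1$ \cite[Corollary IV.2.11]{EN}; compare \cite{V2,Wa}. The resolvents for different $k$ agree by analytic continuation, so they preserve smoothness. For smooth $f$, the equation $\phi'-G\phi=t^ie^{-jt}f$ then has the solution
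\[
\phi=\operatorname*{Res}_{\sigma=-j}\ i!\,(\sigma+j)^{-i-1}e^{\sigma t}(\sigma-G)^{-1}f.
\]
This is $e^{-jt}$ times a polynomial in $t$ with smooth coefficients.

The coefficients in \eqref{eq:box} are smooth in $(e^{-t},z)$. We can therefore solve \eqref{eq:main} term by term with a formal series $Q+\sum_{j\geq1}e^{-jt}p_j(t,z)$, where each $p_j$ is a polynomial in $t$. We sum the series asymptotically and cut it off outside $B_{R+1}$. This gives a function $u_0$ on spacetime, with bounded derivatives in the sense of \eqref{eq:bounds}. Let $f_0=\chi(z)(\Box_gu_0+W'(u_0))$, where $\chi=1$ on $B_R$ and $\chi$ is supported in $B_{R+1}$. Then $f_0=O(e^{-Nt})$ for every $N$, with all derivatives.

We solve the following equation on $Y$ backward in time, with zero data at a large time $t_*$:
\[
\Box_gw+W'(u_0+w)-W'(u_0)=-f_0.
\]
The manifolds $(Y,k_t)$ have uniformly bounded geometry. While $|w|\leq1$, the standard energy estimate and Moser's inequality give
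\[
\|w(t)\|_{H^{k+1}(k_t)}+\|\pd_tw(t)\|_{H^k(k_t)}\leq C_k\int_t^\infty e^{C_k(s-t)}\|f_0(s)\|_{H^k(k_s)}\,ds.
\]
The right side is $O(e^{-Nt})$ for every $N$, independently of $t_*$. By continuity, $w$ exists and obeys these bounds on $[t_1,t_*]$ for a fixed large $t_1$. Letting $t_*\to\infty$ along a subsequence gives a rapidly decaying limit $w$. We take $U=u_0+w$.
\end{proof}

\begin{proof}[Proof of the converse in Theorem~\ref{thm:resolution}]
Choose $R\geq20$ so that each pair $(Q_j,ZQ_j)$ is much smaller than $\epsilon_*$ in $C^{n+1}(\{|z|\geq R-10\})$. Let $U_j$ be given by Lemma~\ref{lem:local} for $Q_j$, $y_j$, and the radius $4R$. At a large time $t_2$, we multiply the Cauchy data of $U_j$ by $1-\vartheta(|z|/2R)$ and add them. Let $u$ be the maximal solution with these data.

By \eqref{eq:basic}, $u=U_j$ on the region $|z|\leq2R$ around $y_j$. If $e^td_*(y)\geq R$, then Lemma~\ref{lem:small} applies at $(s,y)$ with $s=\max\{t_2,\log(R/d_*(y))\}\leq t$, provided that $t_2$ is large. Hence $u$ is uniformly bounded throughout its existence, and so it is global. The same lemma shows that $Q_y=0$ unless $y$ is one of the $y_j$. The profile at $y_j$ agrees with $Q_j$ on $B$, and so everywhere by Corollary~\ref{cor:unique}. Proposition~\ref{prop:decomp} finishes the proof.
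\end{proof}

\section{Boundedness of global solutions}\label{sec:bounded}

In this section we prove Theorem~\ref{thm:bounded}. Let $u$ be a global solution, and set
\[
\mathbf e=1+|\pd_tu|^2+|\nabla u|^2_{k_t}+|u|^{p+1},\qquad F_y(t)=\int_{B(y,2e^{-t})}\mathbf e\,dk_t .
\]
The energy $E$ degenerates at the horizon and need not be positive. We remove the degeneracy by averaging over $y$, and we correct the sign with a virial identity.

\begin{prop}\label{prop:average}
If \textup{(A1)} and \textup{(A2)} hold, then $\int_t^{t+1}F_y$ is bounded uniformly in $y$ and in large $t$. If $\kappa=0$, then $F_y(t)$ itself is bounded.
\end{prop}

\begin{proof}
We first define the energy on an exact light cone. Extend $\bar g=x^2g=-dx^2+h$ smoothly across $x=0$. Near $(0,y)$, define $\Gamma_y$ by $\Gamma_y(\exp^{\bar g}_{(0,y)}\xi)=\bar g(\xi,\xi)$, and let $K_y=-\frac12\operatorname{grad}_{\bar g}\Gamma_y$. By the Gauss lemma, $\{\Gamma_y=0,\ x>0\}$ is a null hypersurface with future-directed null generator $K_y$. In normal coordinates $\eta$ at $y$, we have $\Gamma_y=|\eta|^2-x^2$ up to terms of third order. On $|z|\leq2$ this gives the following, with all derivatives:
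\[
e^{2t}\Gamma_y=|z|^2-1+O(e^{-t}),\quad K_y=T-Z+O(e^{-t}),\quad\mathcal L_{K_y}g=O(e^{-t}).
\]
The tensor $\mathbb T=du\otimes du-g\,\big(\frac12g^{-1}(du,du)+W(u)\big)$ is divergence free, and $|\mathbb T|\leq C\mathbf e$ by (A1). Let
\[
\cE_y(t)=\int_{\{\Gamma_y(t,\cdot)\leq0\}}\mathbb T(K_y,T)\,dk_t .
\]
The flux through the cone is a positive multiple of $\mathbb T(K_y,K_y)=|K_yu|^2$. For a fixed large $t_1$, the divergence theorem thus gives
\begin{equation}\label{eq:cone}
\cE_y(t)\leq C+C\int_{t_1}^te^{-s}F_y(s)\,ds .
\end{equation}

Fix $y_0\in Y$, a large integer $j$, and a small $\delta>0$. Let $\psi(y)=\exp(-\delta e^jd(y,y_0))$. For $|t-j|\leq1$ we have $|\nabla\psi|_{k_t}\leq C\delta\psi$ and $\int\psi\,dk_t\leq C_\delta$. We claim that for these times,
\begin{equation}\label{eq:averaged}
\begin{split}
\frac1{|B|}\int_Y\psi(y)\cE_y(t)\,dk_t(y)={}&\int_Y\psi\Big(\tfrac12|\pd_tu|^2+\tfrac12|\nabla u|_{k_t}^2+W(u)\Big)dk_t\\
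&+O(\delta+e^{-j})\int_Y\psi\,\mathbf e\,dk_t .
\end{split}
\end{equation}
To see this, exchange the order of integration, fix the point $y'$ at which $\mathbb T$ is evaluated, and write $y=\exp_{y'}(e^{-t}\xi)$. The domain of integration lies between two balls $|\xi|\leq1\pm Ce^{-t}$, and $\psi(y)\,dk_t(y)=(1+O(\delta+e^{-t}))\psi(y')\,d\xi$. In the coordinates centered at $y'$, the value of $K_y$ at $z=0$ is $T+\xi\cdot\pd_z+O(e^{-t})$. The term linear in $\xi$ has integral zero over $B$, which proves \eqref{eq:averaged}.

Let $\chi_j(t)=(1-(t-j)^2)_+^N$, where $\frac1N\leq\frac12-\frac1{p+1}$. We multiply \eqref{eq:main} by $\chi_j\psi u$ and integrate against $dk_t\,dt$:
\[
\iint\chi_j\psi\big(|\nabla u|^2_{k_t}-|\pd_tu|^2+u\cdot W'(u)\big)=\iint u\cdot\big(\chi_j'\psi\,\pd_tu-\chi_j\langle\nabla\psi,\nabla u\rangle_{k_t}\big).
\]
Since $|\chi_j'|\leq C\chi_j^{1/2}\chi_j^{1/(p+1)}$, Young's inequality bounds the right side in absolute value by $C\delta\iint\chi_j\psi\mathbf e+C_\delta$. We integrate \eqref{eq:averaged} against $\chi_j\,dt$ and subtract $\kappa$ times this identity. By (A2), the resulting density satisfies
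\[
(\tfrac12+\kappa)|\pd_tu|^2+(\tfrac12-\kappa)|\nabla u|^2_{k_t}+W(u)-\kappa\,u\cdot W'(u)\geq c\,\mathbf e-C.
\]
We fix $\delta$ so small that the errors are absorbed for all $j\geq j_0$, with $j_0$ large. Then
\[
\iint\chi_j\psi\,\mathbf e\,dk_t\,dt\leq C+C\iint\chi_j(t)\psi(y)\cE_y(t)\,dk_t(y)\,dt .
\]

Let $M_j=\sup_y\int\chi_jF_y\,dt$, which is finite because $u$ is smooth and global. We insert \eqref{eq:cone} and use $dk_t\leq C\,dk_j$. As $\psi\geq c$ on $B(y_0,2e^{-t})$ and $y_0$ is arbitrary, we obtain
\[
M_j\leq C+C\sup_y\int_{t_1}^\infty e^{-s}F_y(s)\Big(\int_s^\infty\chi_j\,dt\Big)ds .
\]
For $s\geq j$ the inner integral is at most $\chi_j(s)$, because $\chi_j$ decreases there. For $j_0\leq s\leq j$ it is at most $C\sum_{i=j_0}^j\chi_i(s)$. Hence
\[
M_j\leq C+C\sum_{i=j_0}^je^{-i}M_i .
\]
For large $j$ the term $i=j$ can be absorbed, and the discrete Gronwall inequality shows that $M_j$ is bounded. This is the first claim. It implies $\cE_y(t)\leq C$ by \eqref{eq:cone}. If $\kappa=0$, the second claim now follows from \eqref{eq:averaged} and (A2).
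\end{proof}

We require one local Strichartz estimate, which is a special case of the results of Tataru \cite{Ta}. If $(\gamma^{ij})$ is uniformly positive and bounded in $C^2([0,1]\times\R^3)$, then on any subinterval of $[0,1]$,
\begin{equation}\label{eq:strichartz}
\|w\|_{L^4L^{12}}\leq C\big(\|\nabla_{\tau,\zeta}w\|_{L^\infty L^2}+\|(\pd_\tau^2-\gamma^{ij}\pd_i\pd_j)w\|_{L^1L^2}\big).
\end{equation}
Here $w$ has compact spatial support, and $C$ depends only on the bounds for $\gamma$.

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
Write $U=U_y$ and take norms over $B_2$. We first show that $H(t)=1+[U]_0(t)$ is bounded. Since $H^2+\|U\|_{L^{p+1}}^{p+1}\leq CF_y$, this is clear if $\kappa=0$. Otherwise $(n-1)(p-1)\leq4$, and the Gagliardo--Nirenberg inequality gives
\[
\|U\|_{L^{2p}}^p\leq CH^\sigma\|U\|_{L^{p+1}}^{p-\sigma},\qquad\sigma=\frac{n(p-1)}{n+2-(n-2)p}\leq p.
\]
A direct calculation shows that $(n-1)(p-1)\leq4$ implies $\frac{\sigma-1}2+\frac{p-\sigma}{p+1}\leq1$. Whether or not $\sigma\geq1$, we obtain $\|W'(U)\|_{L^2}\leq CF_yH$. By Proposition~\ref{prop:average}, each interval $[t-1,t]$ contains a time at which $H\leq C$. Starting from that time, \eqref{eq:basic} and Gronwall's inequality bound $H(t)$. This proves the theorem when $n=1$.

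For $n=2,3$ we claim that
\begin{equation}\label{eq:sublinear}
\|W'(U)\|_{H^1}\leq f_y(t)\,(1+[U]_1)^{\theta},\qquad\theta<1,\quad\sup_{y,t}\int_t^{t+1}f_y<\infty.
\end{equation}
If $n=2$, all $L^q$ norms of $U$ with $q<\infty$ are bounded. Then $\|W'(U)\|_{H^1}\leq C(1+\|\nabla U\|_{L^4})$, which gives \eqref{eq:sublinear} with $\theta=\frac12$.

If $n=3$, we may assume that (A1) holds with $3\leq p<5$. For a large time $s$, define $\tilde u$ by \eqref{eq:comoving} and let
\[
X(\tau)=\sup_y\|\tilde u\|_{L^4([0,\tau];L^{12}(B))}.
\]
We apply \eqref{eq:strichartz} to $\tilde u$ times a cutoff that equals $1$ on $B$ and is supported in $B_2$. The lower-order terms are bounded because $H$ is. The $L^6$ norm is also bounded, so $\|\tilde u\|_{L^{2p}}^p\leq C\|\tilde u\|_{L^{12}}^{2p-6}$. Covering $B(y,2e^{-s})$ by boundedly many balls of half the radius, we find
\[
X(\tau)\leq C+C\tau^{\frac{5-p}2}X(\tau)^{2p-6}.
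\]
By continuity, $X\leq C$ on an interval of fixed length. As $s$ is arbitrary, $\int_t^{t+1}\|U\|_{L^{12}}^4$ is bounded. Now let $\frac1q=\frac12-\frac{p-1}{12}$. Then
\[
\|W'(U)\|_{H^1}\leq C(1+\|U\|_{L^{12}})^{p-1}(1+\|\nabla U\|_{L^q}),
\]
and $\|\nabla U\|_{L^q}\leq C\|U\|_{H^2}^{(p-1)/4}$. This proves \eqref{eq:sublinear} with $\theta=\frac{p-1}4$.

Since $n\leq3$, the estimate \eqref{eq:redshift} holds with $k=1$. Together with \eqref{eq:sublinear}, it gives
\[
\sup_{[t_1,t]}[U]_1\leq C+C\Big(1+\sup_{[t_1,t]}[U]_1\Big)^\theta,
\]
with $C$ independent of $t$ and $y$. Hence $U_y$ is uniformly bounded in $H^2(B_2)\subset L^\infty(B_2)$, and so $u$ is bounded.
\end{proof}

\end{document}
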